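# An Efficient Approximation Scheme for Total Weighted Tardiness on One Machine

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic $(1+\varepsilon)$-approximation algorithm for the classical scheduling problem $1\|\sum w_jT_j$. It uses $f(\varepsilon)\,nL^5$ arithmetic operations, where $n$ is the number of jobs and $L$ is the bit length of the numbers involved. The best previous polynomial-time ratio was $4+\varepsilon$, and the existence of a polynomial-time approximation scheme (PTAS) was open. No fully polynomial scheme (FPTAS) exists unless P = NP, so this settles the approximability of the problem.

## 1. Introduction

We are given $n$ jobs. Job $j$ has an integer processing time $p_j\ge1$, weight $w_j\ge1$ and due date $d_j\ge0$. A schedule is an ordering of the jobs on one machine, starting at time 0. If job $j$ completes at time $C_j$, its *tardiness* is $T_j=\max\{0,C_j-d_j\}$. The goal is to minimize $\sum_j w_jT_j$, and OPT denotes the minimum.

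Put $P=\sum_jp_j$ and $L=\lceil\log_2(2P\max_jw_j)\rceil$. We may assume $d_j\le P$, since lowering a larger due date to $P$ changes no tardiness.

### Previous results

The problem is strongly NP-hard [14, 16], so it has no FPTAS unless P = NP. FPTASs exist for unit weights [15] and for a fixed number of distinct due dates [13]. For general instances, the following guarantees were known.

| Ratio | Time | Source |
|---|---|---|
| $n-1$ | polynomial | Cheng, Ng, Yuan and Liu [8] |
| $16$ | polynomial | Bansal and Pruhs [4] |
| $4+\varepsilon$ | polynomial | Cheung, Mestre, Shmoys and Verschae [9] |
| $1+\varepsilon$ | quasi-polynomial, for quasi-polynomially bounded data | Antoniadis et al. [1] |

The last three results allow arbitrary nondecreasing cost functions. Armbruster, Rohwedder and Wiese [3] recently gave a $(1+\varepsilon)$-approximation for weighted tardiness with release dates and preemption. It also takes quasi-polynomial time and needs quasi-polynomially bounded processing times.

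Cheung et al. [9] single out the gap: "No polynomial approximation scheme is known even for the special case of weighted total tardiness." To my knowledge, their ratio $4+\varepsilon$ has remained the best in polynomial time.

### New results

**Theorem 1.** For every $\varepsilon\in(0,1]$, a deterministic algorithm finds a schedule with $\sum_jw_jT_j\le(1+\varepsilon)\mathrm{OPT}$. It uses $2^{2^{O(1/\varepsilon)}}\,nL^5$ arithmetic operations on integers of $O(L+1/\varepsilon)$ bits.

The exponent of the input size does not depend on $\varepsilon$, so this is an efficient PTAS. There is no restriction on the magnitudes of the data. For polynomially bounded data and fixed $\varepsilon$, the time is nearly linear in $n$.

Theorem 2, in Section 5, extends the result to job-dependent polynomial costs, such as $\sum w_jT_j^2$, and to a machine of varying speed.

### Approach and credit

Rounding processing times or due dates is unsafe here, because a change of one unit can turn an optimum of zero into a positive one.

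We use the idea behind the multiperiod knapsack FPTAS of Gao, Birge and Gupta [11], which builds on Chan's functional approach [7]. They describe a subproblem by a monotone step function of the available capacity. They keep the capacity axis exact and round only the function values after each combination step. In their setting the functions are combined along a chain of periods. We combine them along a tree of time intervals, where the argument is the capacity freed by postponing jobs across the whole interval. As in their soft-capacity algorithm, and originally in Ibarra and Kim [12], we treat large items separately and take small items greedily by density.

The tree comes from work on weighted flow time by Batra, Garg and Kumar [5], Rohwedder and Wiese [17], and Armbruster, Rohwedder and Wiese [2]. In particular, Section 3 adapts the reduction of [17], which cuts each job's delay into independently paid pieces along a grid with random scale and shift. The flow-time algorithms are pseudopolynomial, and become polynomial through a reduction designed for flow time [10]. Our step functions remove the need for such a reduction. We derandomize the shift with the odd-denominator trick from computational geometry [6].

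Throughout, $\delta=1/\lceil10/\varepsilon\rceil$.

## 2. A covering problem on trees

An instance of **$M$-bounded tree cover** is a rooted forest with the following data.

- Each leaf has a nonnegative integer *demand*.
- Each internal node $v$ has ordered children $v_1,\dots,v_q$, where $q\le M$ may depend on $v$. It *owns* a possibly empty set of *pieces*.
- Each piece $i$ has a positive integer *size* $p_i$, a positive integer *weight* $\omega_i$, and a *type*. A type consists of a first index $b\in\{1,\dots,q\}$ and integer multipliers $1\le\gamma(b)\le\dots\le\gamma(q)\le M$.
- At most $M$ different types occur at any one node.

A solution either leaves a piece unused, at no cost, or gives it a last index $r\in\{b,\dots,q\}$. In the second case the piece costs $\omega_i\gamma(r)$ and supplies $p_i$ to every leaf in the subtrees of $v_b,\dots,v_r$. A solution is a *cover* if every leaf receives at least its demand.

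**Proposition 1.** Consider a feasible instance with $N$ nodes and pieces in total, height at most $h$, and total weight at most $2^\Lambda$, where $1\le h\le\Lambda$. A cover of cost at most $\exp(3\delta)$ times the minimum can be found with $2^{(M/\delta)^{O(1)}}N\Lambda^4$ operations.

The proof uses a floating-point rounding. For integers $E\ge1$ and $y\ge0$, let $R_E(y)$ be the least number that is at least $y$ and has the form $i2^t$, with integers $0\le i\le2E$ and $t\ge0$. Put $R_E(\infty)=\infty$. The map $R_E$ is monotone, and
$$y\le R_E(y)\le(1+1/E)\,y. \tag{1}$$
Indeed, $R_E(y)=y$ for $y\le2E$. Otherwise $E2^t<y\le2E2^t$ for some $t\ge 1$, and we can round $y$ up to a multiple of $2^t$.

Any interval $[x,2x)$ with $x>0$ contains at most $2E$ values of $R_E$, since it contains at most one for each $i\ge 1$.

### 2.1 A short menu at each node

A *local choice* $\sigma$ at $v$ specifies how the pieces owned by $v$ are used. Let $\operatorname{cost}(\sigma)$ be their cost, and let $y_r(\sigma)$ be their supply to each leaf in the subtree of $v_r$.

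**Lemma 2.** For each internal node $v$ we can list a set $\mathcal M_v$ of at most $2^{(M/\delta)^{O(1)}}\Lambda$ local choices with the following property. For every local choice $\sigma$ there is $\sigma'\in\mathcal M_v$ such that
$$y_r(\sigma')\ge y_r(\sigma)\ \text{ for all } r,\qquad \operatorname{cost}(\sigma')\le(1+\delta)^2\operatorname{cost}(\sigma).$$

*Proof.* Within this proof, replace each weight $\omega_i$ by $R_{1/\delta}(\omega_i)$. By (1), it suffices to prove the lemma with factor $1+\delta$ for these weights. Put the choice that uses no piece in the menu, and let $\sigma$ be any other choice.

*Classes.* Let $U$ be the power of two such that the total weight of the pieces used by $\sigma$ lies in $[U,2U)$. Since multipliers are at least 1, $\operatorname{cost}(\sigma)\ge U$. Put
$$\theta=\frac{\delta U}{2M^2},\qquad Z=\frac{2U}{\theta}=\frac{4M^2}{\delta}.$$
Call a piece *light* if $\omega_i<\theta$ and *heavy* if $\theta\le\omega_i<2U$. The remaining pieces are unused by $\sigma$ and stay unused.

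The light pieces of one type form a *light class*. The heavy pieces of one type and one weight form a *heavy class*. The number of classes is at most
$$G=M\bigl(1+(2/\delta)\lceil\log_2Z\rceil\bigr).$$

Sort each class by nonincreasing $p_i/\omega_i$. If $A$ is a prefix of a class and $S$ is a subset of the same class, then
$$\omega(A)\ge\omega(S)\ \Longrightarrow\ p(A)\ge p(S). \tag{2}$$
This is trivial if $A$ is empty. Otherwise, let $\kappa$ be the last ratio in $A$. Then
$$p(A\setminus S)\ge\kappa\,\omega(A\setminus S)\ge\kappa\,\omega(S\setminus A)\ge p(S\setminus A).$$

For $\nu\in\{0,\dots,Z\}$, define a prefix $A(\nu)$ of each class. In a heavy class it consists of the first $\nu$ pieces. In a light class it is the shortest prefix of weight at least $\nu\theta$. If the required prefix does not exist, $A(\nu)$ is the whole class.

*Replacement.* Fix a class, with first index $b$ and multipliers $\gamma$. For $b\le r\le q$, let $S_r$ be the set of its pieces that $\sigma$ uses with last index at least $r$. Then $S_b\supseteq\dots\supseteq S_q$. The class contributes $p(S_r)$ to $y_r$. With $\gamma(b-1)=0$, its cost is
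$$\sum_{r=b}^q\bigl(\gamma(r)-\gamma(r-1)\bigr)\,\omega(S_r). \tag{3}$$
Conversely, every nested sequence of subsets describes a valid way to use the class.

Replace $S_r$ by $A(\nu_r)$, where $\nu_r=|S_r|$ in a heavy class and $\nu_r=\lceil\omega(S_r)/\theta\rceil$ in a light class. We have $\nu_r\le Z$ because $\omega(S_r)<2U$. The numbers $\nu_r$ are nonincreasing in $r$, so the new sets are nested. Doing this in every class defines $\sigma'$.

In a heavy class, $\omega(A(\nu_r))=\omega(S_r)$. In a light class,
$$\omega(S_r)\le\omega(A(\nu_r))\le\omega(S_r)+2\theta.$$
By (2), no supply decreases. By (3), heavy classes keep their cost, and each of the at most $M$ light classes becomes more expensive by at most $2\theta M$. The total increase is at most $2\theta M^2=\delta U\le\delta\operatorname{cost}(\sigma)$.

*Counting.* The choice $\sigma'$ is determined by $U$ and the integers $\nu_r$ of all classes. There are $O(\Lambda)$ values of $U$, and at most $(Z+1)^{MG}$ possibilities for the integers. We put all of the resulting choices in $\mathcal M_v$. ∎

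### 2.2 Proof of Proposition 1

For a node $v$ and an integer $z\ge0$, let $F_v(z)$ be the minimum cost of covering the leaves of the subtree of $v$ with pieces owned in that subtree, when every leaf also receives $z$ units for free. The value is $\infty$ if this is impossible.

At a leaf, $F_v(z)$ is $0$ if $z$ is at least the demand, and $\infty$ otherwise. At an internal node, fixing the local choice makes the children's subproblems independent. Hence
$$F_v(z)=\min_\sigma\Big[\operatorname{cost}(\sigma)+\sum_{r}F_{v_r}\bigl(z+y_r(\sigma)\bigr)\Big]. \tag{4}$$
The minimum cost of a cover is the sum of $F_v(0)$ over the roots.

The algorithm sets $\widetilde F_v=F_v$ at the leaves. Working upwards, it computes
$$\widetilde F_v(z)=R_{h/\delta}\Big(\min_{\sigma\in\mathcal M_v}\Big[\operatorname{cost}(\sigma)+\sum_r\widetilde F_{v_r}\bigl(z+y_r(\sigma)\bigr)\Big]\Big). \tag{5}$$
By induction, all these functions are nonincreasing.

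*Accuracy.* We claim that a node $v$ of height $t$ satisfies
$$F_v\le\widetilde F_v\le(1+\delta)^2(1+\delta/h)^tF_v. \tag{6}$$
This holds at leaves, and the left inequality follows from (4) and (5) by induction.

For the right inequality, let $\sigma$ attain the minimum in (4), and use the corresponding $\sigma'$ from Lemma 2 in (5). Monotonicity and the induction hypothesis give
$$\widetilde F_v(z)\le(1+\delta/h)(1+\delta)^2\Big[\operatorname{cost}(\sigma)+(1+\delta/h)^{t-1}\sum_rF_{v_r}\bigl(z+y_r(\sigma)\bigr)\Big].$$
This proves (6). The factor $(1+\delta)^2$ does not accumulate, because it applies only to each node's own cost. At the roots, the factor in (6) is at most $\exp(3\delta)$.

*Recovering a cover.* Start at each root with $z=0$. At node $v$, pick a minimizer $\sigma$ in (5), and continue at each child $v_r$ with argument $z+y_r(\sigma)$. By induction, this covers the subtree at cost at most $\widetilde F_v(z)$.

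*Time.* By (6), the finite values of $\widetilde F_v$ are $O(M2^\Lambda)$. They are also values of $R_{h/\delta}$. So $\widetilde F_v$ has at most $J=O(h(\Lambda+\log M)/\delta)$ steps. We store each value with the exact least $z$ at which it is attained.

For a fixed $\sigma$, the bracket in (5) is a sum of shifted step functions. It has $O(MJ)$ steps, which we find by merging the children's lists. To minimize over $\mathcal M_v$, we sort all resulting pairs $(z,\text{value})$ by $z$ and take running minima. We then round and delete repeated values. Each node therefore takes $2^{(M/\delta)^{O(1)}}\Lambda^4$ operations.

Building a menu requires sorting the node's pieces and making $O(M)$ passes over them for each entry. There are at most $2^\Lambda$ pieces, so this work also fits the claimed bound, as does recovering the cover. ∎

## 3. From tardiness to tree cover

Write $c(t)=\max\{t,0\}$ for the work the machine can do by time $t$, and let $H=P$ be the time horizon. All time intervals below are sets of integers.

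### 3.1 Tardiness as covering

Define the *excess* at time $t$ by
$$D(t)=\sum_{j:\,d_j\le t}p_j-c(t).$$
For integers $e_j\ge d_j$, consider the standard covering condition (compare [4, 9]):
$$\sum_{j:\,d_j\le t<e_j}p_j\ \ge\ D(t)\qquad\text{for all integers }t. \tag{7}$$

**Lemma 3.** For every schedule, the numbers $e_j=d_j+T_j$ satisfy (7). Conversely, if (7) holds, then ordering the jobs by nondecreasing $e_j$ gives $T_j\le e_j-d_j$ for all $j$.

*Proof.* Since $e_j\ge d_j$, condition (7) is equivalent to $\sum_{j:e_j\le t}p_j\le c(t)$ for all $t$. This holds for a schedule, because every job with $d_j+T_j\le t$ is complete by time $t$.

Conversely, in the stated order, job $j$ and its predecessors have total processing time at most $\sum_{i:e_i\le e_j}p_i\le c(e_j)$. Hence $C_j\le e_j$. ∎

### 3.2 The construction

**Grids.** Let $k$ be the least odd integer with $k\ge27/\delta$, and let $K=2^k$. We build one tree cover instance for each of the $k^2$ pairs
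$$(\rho,u)\in\{1,\dots,k\}\times\{0,\dots,k-1\}.$$

Put $\lambda_0=1$ and $\lambda_\ell=2^{\rho+(\ell-1)k}$ for $\ell\ge1$. Each ratio $\lambda_{\ell+1}/\lambda_\ell$ is a power of two between $2$ and $K$. Let $h$ be the least index with $\lambda_h>H$. Then $1\le h\le L$ and $\lambda_h\le KH$.

Let $s=\lfloor u\lambda_h/k\rfloor$. For $0\le\ell\le h$, the *$\ell$-points* are the integers in $s+\lambda_\ell\mathbb Z$. An *$\ell$-cell* is an interval $[x,x+\lambda_\ell)$, where $x$ is an $\ell$-point. The children of an $(\ell+1)$-cell are the at most $K$ $\ell$-cells it contains, ordered from left to right.

**Pieces.** Fix a job $j$. Put $a_0=d_j$. For $1\le\ell\le h$, let $a_\ell$ be the first $\ell$-point that is at least $d_j+\lambda_\ell$. Thus
$$\lambda_\ell\le a_\ell-d_j<2\lambda_\ell\qquad(1\le\ell\le h), \tag{8}$$
and $a_0<a_1<\dots<a_h$.

For $0\le\ell<h$, the interval $[a_\ell,a_{\ell+1})$ ends at an $(\ell+1)$-point and is shorter than $2\lambda_{\ell+1}$. So it meets at most two $(\ell+1)$-cells. Its nonempty intersections with these cells are the *stage-$\ell$ pieces* of $j$. Each piece is owned by its cell and is the union of a suffix of that cell's children. The pieces of $j$ partition $[d_j,a_h)$, and $a_h>d_j+H$.

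Let $d_j^\ell$ be the last $\ell$-point that is at most $d_j$. A stage-$\ell$ piece $[a,a')$ may be left unused, or used with an *end* $x$, which is an $\ell$-point with $a<x\le a'$. It then supplies $p_j$ at every time in $[a,x)$ and costs $w_j(x-d_j^\ell)$.

By (8), the $\ell$-point $a_{\ell+1}-2\lambda_{\ell+1}$ lies before $d_j$, so it is at most $d_j^\ell$. Therefore
$$\lambda_\ell\le x-d_j\le x-d_j^\ell\le2\lambda_{\ell+1}\le2K\lambda_\ell. \tag{9}$$

In the language of Section 2, the piece has size $p_j$, weight $w_j\lambda_\ell$ and multipliers $(x-d_j^\ell)/\lambda_\ell$. By (9), the multipliers are consecutive integers in $[1,2K]$. A type is thus determined by its first index and its last multiplier, so each cell has at most $2K^2$ types.

**The forest.** Call a cell *active* if it or one of its descendants owns a piece. The internal nodes of the forest are the active cells, and the leaves are their inactive children. The demand of a leaf $Q$ is $\max\{0,\max_{t\in Q}D(t)\}$. This is an $M$-bounded instance with $M=2K^2$.

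Every solution gives the same supply to all times in one leaf. If $D(t)>0$, then $\min_jd_j\le t<H$, so $t$ lies in a piece and hence in a leaf. Consequently,
$$\text{a solution is a cover}\iff\text{its supply at every time }t\text{ is at least }D(t). \tag{10}$$

**Size.** There are at most $2nh$ pieces. An active $\ell$-cell meets the interval $[d_j,a_\ell)$ of some job $j$, and by (8) that interval meets at most two $\ell$-cells. So there are at most $2nh$ active cells and at most $2nhK$ leaves. The total weight is $2^{O(L+k)}$.

The demands are easy to compute. The 1-cell containing $d_j$ owns the first piece of $j$, so every leaf is either a single time or contains no due date. In both cases, $D$ is largest at the leaf's first time. We evaluate it there by binary search in the sorted due dates, using prefix sums.

### 3.3 The construction nearly preserves the optimum

**Lemma 4.** For every $(\rho,u)$, a cover of cost $X$ yields a schedule with $\sum_jw_jT_j\le X$.

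*Proof.* Let $e_j$ be the largest end of a used piece of $j$, or $d_j$ if none is used. The pieces of $j$ are disjoint. So together they supply at most $p_j$ at each time in $[d_j,e_j)$, and nothing elsewhere. By (10), condition (7) holds, and Lemma 3 gives a schedule with $T_j\le e_j-d_j$. If $e_j>d_j$, the piece with end $e_j$ alone costs at least $w_j(e_j-d_j)$. ∎

**Lemma 5.** All $k^2$ instances are feasible, and at least one has a cover of cost at most $(1+\delta)\mathrm{OPT}$.

*Proof.* Take an optimal schedule and put $e_j=d_j+T_j$. For each $(\rho,u)$, use exactly those pieces $[a,a')$ of $j$ that have $a<e_j$. If such a piece has stage $\ell$, let its end be the smaller of $a'$ and the first $\ell$-point that is at least $e_j$. Job $j$ then supplies $p_j$ throughout $[d_j,e_j)$. By Lemma 3 and (10), this is a cover.

We bound its expected cost when $(\rho,u)$ is uniformly random. Jobs with $T_j=0$ cost nothing, so fix a job with $T=T_j\ge1$. Define $m$ by
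$$\lambda_m\le T<\lambda_{m+1}.$$
The index $m$ depends on $\rho$ but not on $u$, and $m<h$ because $T\le H$. Put $\mu=\lambda_m$ if $m\ge1$, and $\mu=0$ if $m=0$. Let $B$ be the event that an $(m+1)$-point lies strictly between $d_j$ and $e_j$.

We consider the stages in three groups.

- *Stages above $m$.* None of these pieces is used, since $a_{m+1}\ge d_j+\lambda_{m+1}>e_j$.
- *Stages below $m$.* Each stage has at most two pieces. By (9), the sum of $x-d_j^\ell$ over the used ones is at most $4\sum_{\ell=1}^m\lambda_\ell\le8\mu$.
- *Stage $m$.* A used piece has end $x\le e_j+\lambda_m-1$, and $d_j^m\ge d_j-\lambda_m+1$. So it costs at most $w_j(T+2\mu)$. Two such pieces are used only if $B$ occurs, because the second one starts at an $(m+1)$-point.

The cost of job $j$ is therefore at most
$$w_j\,(T+T\,\mathbf 1_B+12\mu). \tag{11}$$

For $\ell\ge1$, the exponent of $\lambda_\ell$ is congruent to $\rho$ modulo $k$. So, as $\rho$ varies, the nonzero values of $\mu$ are distinct powers of two that are at most $T$. Likewise, the values of $\lambda_{m+1}$ are distinct powers of two greater than $T$. Summing the two geometric series gives
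$$\mathbb E[\mu]\le 2T/k,\qquad \mathbb E[T/\lambda_{m+1}]\le2/k. \tag{12}$$

Now fix $\rho$, and write $\lambda=\lambda_{m+1}$ and $u'=(u\lambda_h/\lambda)\bmod k$. Since $\lambda_h/\lambda$ is a power of two and $k$ is odd, $u'$ is uniform modulo $k$. By the definition of $s$, the $(m+1)$-points are exactly the numbers
$$\lfloor i\lambda/k\rfloor\qquad\text{with } i\equiv u'\pmod k.$$
The event $B$ requires such an $i$ with $d_j\le i\lambda/k<e_j$. At most $Tk/\lambda+1$ integers $i$ satisfy these inequalities. Hence $\Pr[B\mid\rho]\le T/\lambda+1/k$, and (12) gives
$$\Pr[B]\le3/k. \tag{13}$$

By (11)–(13), the expected cost of job $j$ is at most $(1+27/k)w_jT\le(1+\delta)w_jT$. Summing over the jobs, the expected cost of the cover is at most $(1+\delta)\mathrm{OPT}$. Some pair $(\rho,u)$ does at least as well. ∎

## 4. Proof of Theorem 1

For each of the $k^2$ pairs $(\rho,u)$, the algorithm does the following.

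1. Build the tree cover instance of Section 3.2.
2. Find a cover using Proposition 1.
3. Convert the cover to a schedule using Lemma 4.

It returns the best of these schedules. By Lemma 5, Proposition 1 and Lemma 4, the cost is at most
$$(1+\delta)\exp(3\delta)\,\mathrm{OPT}\le\exp(\varepsilon/2)\,\mathrm{OPT}\le(1+\varepsilon)\,\mathrm{OPT}.$$
All errors are multiplicative, so this includes the case $\mathrm{OPT}=0$.

Each instance has $M=2K^2=2^{O(1/\varepsilon)}$, $N=O(KnL)$ and $\Lambda=O(L+1/\varepsilon)$. Proposition 1 therefore gives $2^{2^{O(1/\varepsilon)}}nL^5$ operations in total. Since $\log_2n\le L$, this also covers steps 1 and 3. All times, supplies and costs have $O(L+1/\varepsilon)$ bits. ∎

## 5. Nonlinear costs and varying speed

Fix an integer $\alpha\ge1$. Let job $j$ cost $g_j(T_j)$, where $g_j$ is integer-valued, $g_j(0)=0<g_j(1)$, and
$$\frac{T'}{T}\le\frac{g_j(T')}{g_j(T)}\le\Big(\frac{T'}{T}\Big)^{\alpha}\qquad\text{for all integers }1\le T\le T'. \tag{14}$$
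For example, each $g_j$ may be any nonzero polynomial of degree at most $\alpha$ with nonnegative integer coefficients and no constant term.

Also let $c$ be any nondecreasing integer function with $c(t)=0$ for $t\le0$, given with a horizon $H$ such that $c(H)\ge P$. A job completes at the first integer $t$ at which $c(t)$ is at least the total processing time of the job and its predecessors. We may assume $d_j\le H$. Now put $L=\lceil\log_2(2PH\max_jg_j(1))\rceil$.

**Theorem 2.** In this setting, a $(1+\varepsilon)$-approximation for $\sum_jg_j(T_j)$ can be computed with $f(\varepsilon,\alpha)\,nL^5$ arithmetic operations and evaluations of $c$ and the $g_j$, for a computable function $f$.

*Proof.* Lemma 3 and the construction of the forest apply unchanged to this $c$ and $H$. Take $k$ to be the least odd integer with $k\ge15\cdot2^\alpha/\delta$. Give a piece of job $j$ with end $x$ the *nominal cost* $g_j(x-d_j)$. Since $g_j$ is increasing, Lemma 4 holds for nominal costs.

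Next consider the cover in the proof of Lemma 5. Fix a job with tardiness $T\ge1$, and write $g=g_j$. By (14), for $1\le y\le2T$,
$$g(y)\le\frac{y}{2T}\,g(2T)\le2^{\alpha-1}\frac yT\,g(T).$$
At stages below $m$, every used end satisfies $x-d_j\le2\lambda_m\le2T$, and these distances sum to at most $8\mu$. These pieces therefore cost at most $4\cdot2^\alpha(\mu/T)g(T)$ in total.

Since $\mu\le T$, each used stage-$m$ piece costs at most
$$g(T+\mu)\le(1+\mu/T)^\alpha g(T)\le(1+2^\alpha\mu/T)\,g(T).$$
So the job's nominal cost is at most $(1+\mathbf 1_B+6\cdot2^\alpha\mu/T)\,g(T)$. By (12) and (13), its expectation is at most
$$\Big(1+\frac{3+12\cdot2^\alpha}{k}\Big)g(T)\le(1+\delta)g(T).$$

It remains to put the costs in the form required in Section 2. For a piece whose first possible end is $x_1$, define
$$\omega=\lceil\delta\,g_j(x_1-d_j)\rceil,\qquad \gamma(x)=\lceil g_j(x-d_j)/\omega\rceil .$$
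Then
$$g_j(x-d_j)\le\omega\gamma(x)\le g_j(x-d_j)+\omega-1\le(1+\delta)\,g_j(x-d_j).$$
By (9) and (14), the multipliers are nondecreasing integers between $1$ and $\Gamma=(2K)^\alpha/\delta$. So the instance is $M$-bounded with $M=K\Gamma^K$, which depends only on $\varepsilon$ and $\alpha$. Its total weight is $2^{O(\alpha(L+k))}$.

The algorithm of Section 4 now runs within the claimed bound and has ratio $(1+\delta)^2\exp(3\delta)\le\exp(\varepsilon/2)\le1+\varepsilon$. ∎

**Scope.** The dependence on $\varepsilon$ is large, so the results are of theoretical interest. They do not cover release dates or arbitrary nondecreasing cost functions.
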